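\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\sph}{\mathbf S}
\newcommand{\e}{\mathbf e}
\newcommand{\B}{\mathcal B_\kappa}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Sharp Dirac--Coulomb eigenvalue bound and rigidity]{Sharp lower bound for Dirac--Coulomb eigenvalues and rigidity of the point charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

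\subjclass[2020]{Primary 81Q10, 35P15; Secondary 35Q41, 26D10}
\keywords{Dirac--Coulomb operator, Callias operator, Kato inequality, Hardy inequality}

\begin{abstract}
We prove the conjecture of Esteban, Lewin and S\'er\'e that a point nucleus gives the lowest Dirac--Coulomb eigenvalue among all charge distributions of the same total charge. If $\mu\ge0$ is a measure on $\R^3$ of mass $0<\nu<1$, then the Dirac operator with potential $-\mu*|x|^{-1}$ has no spectrum in
\[
\bigl(-1,\sqrt{1-\nu^2}\bigr),
\]
and the right endpoint is in the spectrum only for a point charge. In particular, the critical charge for arbitrary nuclei is $1$; the best earlier lower bound known to us is about $0.906$. The result holds, with the appropriate constant, in every dimension $n\ge2$, and the gap estimate extends to sign-changing and matrix-valued potentials. The proof rests on a Hardy--Dirac inequality whose two weights have different centres.
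\end{abstract}

\maketitle

\section{Introduction}

The Dirac operator with a Coulomb potential is the basic model of a relativistic electron bound by nuclei; see~\cite{Th}. For a point nucleus of charge $0<\nu<1$ in $\R^3$, its lowest eigenvalue in the gap $(-1,1)$ is $\sqrt{1-\nu^2}$. Can a different arrangement of the same charge bind the electron more strongly? For the Schr\"odinger operator it cannot, because the ground-state energy is concave in the potential. The eigenvalues of the Dirac operator are saddle values~\cite{DES00}, and this argument does not apply to them.

We first fix the setting. Let $n\ge2$ and $k=(n-1)/2$. Let $\sigma_1,\dots,\sigma_n$ be Hermitian $N\times N$ matrices with $\sigma_i\sigma_j+\sigma_j\sigma_i=2\delta_{ij}$. For a finite Borel measure $\mu\ge0$ on $\R^n$, put
\[
D=-i\sigma\cdot\nabla,\qquad
H_0=\begin{pmatrix}1&D\\ D&-1\end{pmatrix},\qquad
V_\mu(x)=\int\frac{d\mu(a)}{|x-a|}.
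\]
For $n=3$ and the Pauli matrices, $H_0$ is the usual free Dirac operator and $k=1$. If $W$ is a measurable Hermitian matrix potential with $|W|\le V_\mu$ for some $\mu$, we consider $H_0-W$ on the domain
\begin{equation}\label{eq:dom}
\{\Psi\in H^{1/2}(\R^n,\C^{2N}):(H_0-W)\Psi\in L^2\}.
\end{equation}
When this operator is self-adjoint, it is the only self-adjoint realization with domain in $H^{1/2}$, known as the \textit{distinguished} one.

Operators with several Coulomb singularities were studied by Klaus~\cite{Kl} and Briet--Hogreve~\cite{BH}, and general measures by Esteban--Lewin--S\'er\'e~\cite{ELS1,ELS2}. The strongest results on our question that we know of are the following. They are quoted for comparison only.

\begin{theorem}[\cite{ELS1,ELS2}]
Let $n=3$. The operator $H_0-V_\mu$ is self-adjoint if every atom of $\mu$ has mass less than $1$. Let $\nu_1$ be the critical charge below which the lowest eigenvalue cannot reach $-1$ for any $\mu$. Then $\nu_1$ is the best constant for which
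\begin{equation}\label{eq:nu1}
\int\frac{|D\phi|^2}{V_\mu}\ge\nu_1^2\int V_\mu|\phi|^2
\end{equation}
holds for all probability measures $\mu$ and all $\phi\in C_c^\infty$, and
\[
0.906\approx\frac{2}{\pi/2+2/\pi}\le\nu_1\le1 .
\]
For each $\nu<\nu_1$, some measure of mass $\nu$ minimizes the lowest eigenvalue, and it is carried by a compact Lebesgue null set.
\end{theorem}

Esteban, Lewin and S\'er\'e conjectured that $\nu_1=1$ and that the point charge is the minimizer for every $\nu<1$; see~\cite{ELS2} and the problem article~\cite{ELS3}. The question for two equal nuclei goes back to~\cite{Kl,BH}. The conjecture was known for radial measures, where Newton's theorem gives $V_\mu\le\nu/|x|$. The lower bound for $\nu_1$ comes from an inequality of Tix~\cite{Tix} for the free positive-energy subspace. Sharp Hardy--Dirac inequalities with one centre are due to Kato~\cite{Kato}, Dolbeault--Esteban--S\'er\'e~\cite{DES00}, Dolbeault--Esteban--Loss--Vega~\cite{DELV}, Arrizabalaga--Duoandikoetxea--Vega~\cite{ADV} and Cassano--Pizzichillo--Vega~\cite{CPV}.

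We prove both parts of the conjecture, show that the minimizer is unique up to translation, and do so in all dimensions.

The method has a parallel in scalar curvature geometry. Liu~\cite{Liu} obtains a sharp bound involving the bottom of the spectrum in three steps: expand the square of a Callias operator, pass from the spinor to its modulus by a refined Kato inequality, and use the modulus as a test function in a scalar Rayleigh quotient. The pointwise estimate used there is due to Hirsch--Kazaras--Khuri--Zhang~\cite{HKKZ}. We take similar steps for the Callias operator $D-i\kappa$, which appears when $H_0-\lambda$ is put in triangular form. We need a different Kato inequality, adapted to the axis through two centres, and we have to estimate two spinors together. The scalar problem is then solved by the ground-state substitution in the classical spheroidal coordinate of the two-centre problem.

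For $0\le\nu\le k$, write
\[
\Lambda(\nu)=\sqrt{1-\nu^2/k^2}.
\]

\begin{mthm}\label{A}
Let $n\ge2$ and let $\mu\ge0$ be a Borel measure on $\R^n$ of mass $0<\nu<k$. Then $H_0-V_\mu$ is self-adjoint, and the following hold.
\begin{enumerate}
\item $H_0-V_\mu$ has no spectrum in $(-1,\Lambda(\nu))$.
\item If $\Lambda(\nu)$ is in the spectrum, then $\mu=\nu\delta_a$ for some $a\in\R^n$.
\end{enumerate}
\end{mthm}

The bound is attained by the familiar hydrogenic ground state.

\begin{proposition}[Sharpness]\label{sharp}
For $0<\nu<k$, the number $\Lambda(\nu)$ is an eigenvalue of $H_0-\nu/|x|$.
\end{proposition}

We also obtain the variational form of the conjecture, including the critical charge.

\begin{corollary}\label{hardy}
Let $\mu\ge0$ have mass $0<\nu\le k$, and let $\lambda=\Lambda(\nu)$. For every $\phi\in C_c^\infty(\R^n,\C^N)$,
\begin{align}
\int\frac{|D\phi|^2}{1+\lambda+V_\mu}+(1-\lambda)\int|\phi|^2&\ge\int V_\mu|\phi|^2,\label{eq:h1}\\
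\int\frac{|D\phi|^2}{V_\mu}&\ge\frac{k^2}{\nu^2}\int V_\mu|\phi|^2.\label{eq:h2}
\end{align}
In particular, $\nu_1=1$ in \eqref{eq:nu1}.
\end{corollary}

These statements follow by averaging the next inequality over its two centres. For $n=3$ and $a=b$ it is a known one-centre inequality; see~\cite{ADV,CPV}. The new fact is that the constant survives when the centres are separated.

\begin{mthm}\label{B}
Let $n\ge2$, $a,b\in\R^n$ and $-1<\lambda<1$. For every Schwartz function $\Psi\colon\R^n\to\C^{2N}$,
\[
\int|x-a|\,|(H_0-\lambda)\Psi|^2\ge k^2(1-\lambda^2)\int\frac{|\Psi|^2}{|x-b|}.
\]
\end{mthm}

The same inequality controls attractive and repulsive charges separately.

\begin{mthm}\label{C}
Let $\mu_\pm\ge0$ have masses $\nu_\pm<k$, and let $W$ be a measurable Hermitian matrix potential with $-V_{\mu_-}\le W\le V_{\mu_+}$ almost everywhere. Then $H_0-W$ is self-adjoint and has no spectrum in $(-\Lambda(\nu_-),\Lambda(\nu_+))$.
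\end{mthm}

\begin{remark}
Every free Dirac operator $-i\alpha\cdot\nabla+\beta$ is a direct summand of some $H_0$: take $\sigma=\alpha$ and use the embedding $\psi\mapsto(\frac{1+\beta}2\psi,\frac{1-\beta}2\psi)$. Hence Theorem~\ref{A} covers the two-component operator of gapped graphene, for which $n=2$ and $\Lambda(\nu)=\sqrt{1-4\nu^2}$.
\end{remark}

\begin{remark}
We compare each charge distribution with a point. We do not prove that the eigenvalue is monotone in the distances between the nuclei.
\end{remark}

\textbf{Notation.}
Integrals without a specified measure are Lebesgue integrals over $\R^n$. The brackets $\langle\cdot,\cdot\rangle$ denote the $L^2$ product and the induced pairing of $H^{1/2}$ with $H^{-1/2}$, and $\|\cdot\|$ is the $L^2$ or operator norm. We write $r_c=|x-c|$.

\textbf{Plan of the paper.}
Section~\ref{s2} contains the operator-theoretic setting, the Kato inequality and the scalar estimates. Theorem~\ref{B} is proved in Section~\ref{s3}. Section~\ref{s4} shows why two spinors are needed and proves Proposition~\ref{sharp}. Theorems~\ref{A} and~\ref{C} and Corollary~\ref{hardy} are proved in Section~\ref{s5}.

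\section{Preliminaries}\label{s2}

\subsection{Birman--Schwinger operators}
For $-1<\lambda<1$, the Fourier multiplier
\begin{equation}\label{eq:R}
R_\lambda=(H_0-\lambda)^{-1}=(H_0+\lambda)(-\Delta+1-\lambda^2)^{-1}
\end{equation}
maps $H^{-1/2}$ onto $H^{1/2}$ and preserves the Schwartz class. It is increasing in $\lambda$ as a quadratic form.

The Kato--Herbst inequality~\cite{He} states that $\int|\Psi|^2/r_a\le C_n\|\Psi\|_{H^{1/2}}^2$ for $n\ge2$. Hence, if $|W|\le V_\mu$, multiplication by $|W|^{1/2}$ is bounded from $H^{1/2}$ to $L^2$ and from $L^2$ to $H^{-1/2}$. Write $W=S|W|$, where $S(x)$ is the sign of the matrix $W(x)$, taken to be $+1$ on its kernel. The next lemma is standard; cf.~\cite{Ne}.

\begin{lemma}\label{BS}
Let $K=|W|^{1/2}R_\lambda|W|^{1/2}$. If $S-K$ is invertible on $L^2$, then $H_0-W$ is self-adjoint and $\lambda$ is not in its spectrum.
\end{lemma}

\begin{proof}
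Multiplying out shows that
\[
R_\lambda+R_\lambda|W|^{1/2}(S-K)^{-1}|W|^{1/2}R_\lambda
\]
is a two-sided inverse of $H_0-W-\lambda\colon H^{1/2}\to H^{-1/2}$. Its restriction to $L^2$ is bounded, symmetric and injective, and has range \eqref{eq:dom}.
\end{proof}

\subsection{Callias operators and axial modes}\label{ss:modes}
For $\kappa>0$, consider the Callias operator
\[
\B=D-i\kappa,\qquad i\B=\sigma\cdot\nabla+\kappa .
\]
It is a bijection of the Schwartz class, with formal adjoint $D+i\kappa$.

Fix two distinct points $a,b$, and call the line through them the \textit{axis}. Let $\mathscr C$ consist of the $\psi\in C_c^\infty(\R^n,\C^N)$ that vanish near the axis if $n\ge3$, and near $\{a,b\}$ if $n=2$. These sets have codimension at least two, hence zero capacity. So every Schwartz function is a limit of elements of $\mathscr C$ in the norm
\begin{equation}\label{eq:norm}
\Bigl(\int(1+|x|)(|\psi|^2+|\nabla\psi|^2)\Bigr)^{1/2}.
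\end{equation}

Choose a unit vector $\e$ along the axis. After a rigid motion, we may write $x=(x',z)$, where $\e$ is the direction of $z=x_n$, the axis is $\{x'=0\}$, and $x'=y\omega$ with $y\ge0$ and $\omega\in\sph^{n-2}$. Put $\sigma_\omega=\sum_{j<n}\omega_j\sigma_j$ and
\[
\mathcal A=\frac{n-2}2-\sum_{i<j<n}\sigma_i\sigma_j(x_i\partial_j-x_j\partial_i).
\]
Then
\begin{equation}\label{eq:cyl}
\sigma\cdot\nabla=\sigma_n\partial_z+\sigma_\omega\Bigl(\partial_y+\frac{n-2}{2y}-\frac{\mathcal A}y\Bigr).
\end{equation}
The operator $\mathcal A$ is the usual spin-orbit operator on $L^2(\sph^{n-2},\C^N)$. It is symmetric, commutes with $\sigma_n$ and anticommutes with $\sigma_\omega$. For $n\ge3$ it preserves each space of spherical harmonics, and $L=\mathcal A-\frac{n-2}2$ satisfies $L(L+n-3)=-\Delta_{\sph^{n-2}}$ and vanishes on constants. Its eigenvalues therefore lie in $\pm(\frac{n-2}2+\{0,1,2,\dots\})$. For $n=3$, $\sigma_3\mathcal A$ is the total angular momentum about the axis. For $n=2$ we have $\sph^0=\{\pm1\}$ and $\mathcal A=0$.

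Choose an orthonormal basis $(e_j)$ of the subspace $\{\sigma_ne=e\}$ of $L^2(\sph^{n-2},\C^N)$ with $\mathcal Ae_j=m_je_j$. If $n=2$, choose each $e_j$ even or odd in $\omega$. The $e_j$ and $\sigma_\omega e_j$ together form an orthonormal basis. Thus every $\psi\in\mathscr C$ is a sum of \textit{modes}
\[
\psi_j=y^{-(n-2)/2}\bigl(u_1(z,y)\,e_j+u_2(z,y)\,\sigma_\omega e_j\bigr)\in\mathscr C,
\]
which are orthogonal on each sphere $\{y,z\text{ fixed}\}$. By \eqref{eq:cyl}, $\sigma\cdot\nabla$ acts on the coefficients $u=(u_1,u_2)$ of the $j$th mode by
\begin{equation}\label{eq:T}
T=\begin{pmatrix}\partial_z&\partial_y+m/y\\ \partial_y-m/y&-\partial_z\end{pmatrix},\qquad m=m_j .
\end{equation}

Call the mode \textit{positive} for $\e$ if $n\ge3$ and $m_j>0$, or if $n=2$ and $e_j$ is even. In the first case $m\ge k-\frac12\ge\frac12$. In the second case $m=k-\frac12=0$ and $u_2=0$ on the axis. Reversing $\e$ exchanges the roles of $e_j$ and $\sigma_\omega e_j$. Hence each mode is positive for one of the two orientations of the axis.

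\subsection{Spectral estimates}
The first lemma is our Kato inequality. The modulus is taken separately in the two eigenspaces of the chirality $\sigma\cdot(x-c)/r_c$, and part of the angular energy is retained in the weights $w_\pm$.

\begin{lemma}\label{kato}
Let $\psi\in\mathscr C$ be a mode that is positive for $\e$, and let $c\in\{a,b\}$. Put $r=r_c$ and $w_\pm=1\pm\e\cdot(x-c)/r$. There are axially symmetric Lipschitz functions $v_\pm$, compactly supported in $\R^n\setminus\{a,b\}$, such that the mean of $|\psi|^2$ over $\omega\in\sph^{n-2}$ is $w_+v_+^2+w_-v_-^2$, and
\[
\int r|\B\psi|^2\ge\sum_\pm\int w_\pm\bigl(r|\nabla v_\pm|^2+(\kappa^2r\mp\kappa)v_\pm^2\bigr).
\]
\end{lemma}

\begin{proof}
Take $c=0$, and write $z=r\cos\theta$, $y=r\sin\theta$ with $0\le\theta\le\pi$. Substitute
\[
\binom{u_1}{u_2}=r^{-1/2}\begin{pmatrix}\cos\frac\theta2&-\sin\frac\theta2\\ \sin\frac\theta2&\cos\frac\theta2\end{pmatrix}\binom{\xi_+}{\xi_-}.
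\]
Then $|u|^2\,dz\,dy=|\xi|^2\,dr\,d\theta$, and \eqref{eq:T} gives
\[
T+\kappa\ \cong\ \begin{pmatrix}\partial_r+\kappa&r^{-1}P_-\\ r^{-1}P_+&-(\partial_r-\kappa)\end{pmatrix},
\qquad P_\pm=\partial_\theta\mp\frac m{\sin\theta}.
\]
In all dimensions, $\xi_-=0$ at $\theta=0$ and $\xi_+=0$ at $\theta=\pi$. The cross terms in $\int r|\B\psi|^2$ are
\[
2\operatorname{Re}\iint\Bigl(\overline{(\partial_r+\kappa)\xi_+}\;P_-\xi_--\overline{P_+\xi_+}\;(\partial_r-\kappa)\xi_-\Bigr)dr\,d\theta .
\]
Integrate the first product by parts in $\theta$ and the second in $r$. There are no boundary terms, and the two results cancel. Hence
\begin{equation}\label{eq:square}
\int r|\B\psi|^2=\sum_\pm\iint\Bigl(r|(\partial_r\pm\kappa)\xi_\pm|^2+\frac1r|P_\pm\xi_\pm|^2\Bigr)dr\,d\theta .
\end{equation}

If $n\ge3$, then
\[
\int_0^\pi|P_\pm\xi_\pm|^2d\theta=\int_0^\pi\Bigl(|\partial_\theta\xi_\pm|^2+\frac{m^2\mp m\cos\theta}{\sin^2\theta}|\xi_\pm|^2\Bigr)d\theta,
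\]
which is nondecreasing in $m$ for $m\ge\frac12$. So for every $n\ge2$ we may replace $m$ by $k-\frac12$ in \eqref{eq:square} without increasing the right-hand side.

Now write $\xi_\pm=r^k\Theta_\pm\eta_\pm$, where $\Theta_\pm=(\sin\theta)^{k-1/2}\sqrt{1\pm\cos\theta}$. The functions $\eta_\pm$ are smooth up to $\theta=0,\pi$; for $n=2$ this uses the boundary values of $\xi_\pm$. We have
\[
P_+\Theta_+=-k\tan\tfrac\theta2\,\Theta_+,\qquad
\tan\tfrac\theta2\,\Theta_+^2=\sin^{2k}\theta,\qquad
\partial_\theta\sin^{2k}\theta=k\bigl(1-\tan^2\tfrac\theta2\bigr)\Theta_+^2 .
\]
An integration by parts, and the symmetry $\theta\mapsto\pi-\theta$ for the lower sign, give
\[
\int_0^\pi|P_\pm(\Theta_\pm\eta_\pm)|^2d\theta=\int_0^\pi\Theta_\pm^2\bigl(|\partial_\theta\eta_\pm|^2+k^2|\eta_\pm|^2\bigr)d\theta .
\]
In the radial variable,
\[
\int_0^\infty r|(\partial_r\pm\kappa)(r^k\eta_\pm)|^2dr
=\int_0^\infty r^{2k}\Bigl(r|\partial_r\eta_\pm|^2+\Bigl(\kappa^2r\mp\kappa-\frac{k^2}r\Bigr)|\eta_\pm|^2\Bigr)dr .
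\]
The terms $k^2/r$ cancel in the sum, and $r^{2k}\Theta_\pm^2=w_\pm r^{n-1}\sin^{n-2}\theta$. Set $v_\pm=|\sph^{n-2}|^{-1/2}|\eta_\pm|$ and use $|\nabla|\eta_\pm||\le|\nabla\eta_\pm|$.
\end{proof}

For the rest of this section, fix $0<\lambda<1$ and put
\[
E=k^2(1-\lambda^2),\qquad p=\tfrac12|a-b|,\qquad s=\tfrac12(r_a+r_b).
\]
By the triangle inequality, $s\ge p$ and $s-p\le r_a,r_b\le s+p$. Our ground states are built from the Gauss hypergeometric functions
\[
\begin{aligned}
h_+(s)&={}_2F_1\Bigl(k+k\lambda,\,k-k\lambda;\,k;\,\frac{p-s}{2p}\Bigr),\\
h_-(s)&={}_2F_1\Bigl(k+k\lambda,\,k-k\lambda;\,k+1;\,\frac{p-s}{2p}\Bigr).
\end{aligned}
\]
Euler's formula~\cite[(15.6.1)]{NIST} writes each of them as an average of $(1+\tau\frac{s-p}{2p})^{-k-k\lambda}$ over $0<\tau<1$ with a positive weight. So they are smooth, positive and decreasing for $s>-p$. The hypergeometric equation and a comparison of power series give
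\begin{gather}
(s^2-p^2)h_\pm''+(ns\mp p)h_\pm'+Eh_\pm=0,\label{eq:ode}\\
(s-p)h_-'+kh_-=kh_+ .\label{eq:c1}
\end{gather}
Applying $(s+p)\partial_s+k$ to \eqref{eq:c1} and using \eqref{eq:ode}, we also get
\begin{equation}\label{eq:c2}
(s+p)h_+'+kh_+=k\lambda^2h_- .
\end{equation}
Define
\[
\ell_\pm(s)=-\frac{(s^2-p^2)\,h_\pm'(s)}{k\,h_\pm(s)},\qquad s\ge p .
\]

\begin{lemma}\label{ell}
We have $0\le\ell_-\le\ell_+\le s-p$ and $\ell_+-\ell_-\le(s-p)/k$. On $\R^n\setminus\{a,b\}$,
\begin{equation}\label{eq:prod}
\Bigl(1-\frac{\ell_+(s)}{r_b}\Bigr)\Bigl(1-\frac{\ell_-(s)}{r_a}\Bigr)\ge\lambda^2,
\end{equation}
and both factors are positive.
\end{lemma}

\begin{proof}
Let $q=h_-/h_+>0$. By \eqref{eq:c1} and \eqref{eq:c2},
\begin{equation}\label{eq:lq}
\ell_+=(s-p)(1-\lambda^2q),\qquad \ell_-=(s+p)(1-1/q).
\end{equation}
Since $h_\pm'\le0$, we have $0\le1-\lambda^2q\le1$ and $0\le\ell_\pm\le s\mp p$.

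The function $Z=(s+p)q'/q$ is smooth on $[p,\infty)$ and satisfies $(s-p)Z=k(\ell_+-\ell_-)$. By \eqref{eq:ode}, the Wronskian $Y=h_-'h_+-h_+'h_-$ obeys
\[
(s^2-p^2)Y'+(ns+p)Y=-2p\,h_+'h_- .
\]
Since $Z=(s+p)Y/(h_+h_-)$, this becomes
\[
(s^2-p^2)Z'+AZ=2pk(1-\lambda^2q),\qquad A=2ks+2p-k(\ell_++\ell_-)\ge2p .
\]
The right-hand side lies in $[0,2pk]$. At a minimum point of $Z$ on an interval $[p,s_1]$ we have $(s^2-p^2)Z'\le0$, so $AZ\ge0$ there. Thus $Z\ge0$, which gives $\ell_-\le\ell_+\le s-p$ and hence $A\ge2p(k+1)$. At a maximum point on $[p,s_1]$ we have $(s^2-p^2)Z'\ge0$, so $AZ\le2pk$ there. Thus $Z\le1$. This proves the bounds on $\ell_\pm$.

Write $r_b=s-p+t$ and $r_a=s+p-t$ with $0\le t\le2p$. By \eqref{eq:lq}, $(s-p-\ell_+)(s+p-\ell_-)=\lambda^2(s^2-p^2)$. Therefore
\[
\begin{aligned}
(r_b-\ell_+)(r_a-\ell_-)&=\lambda^2(s^2-p^2)+t(2p-t+\ell_+-\ell_-)\\
&\ge\lambda^2\bigl(s^2-p^2+t(2p-t)\bigr)=\lambda^2r_ar_b .
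\end{aligned}
\]
Both factors are nonnegative because $\ell_\pm\le s-p\le r_a,r_b$, and so both are positive.
\end{proof}

\begin{lemma}\label{scalar}
Let $\{c,c'\}=\{a,b\}$, $r=r_c$, $\rho=r_{c'}$ and $\mathbf n=(c'-c)/(2p)$. Choose a sign and put $w=1\pm\mathbf n\cdot(x-c)/r$. For every Lipschitz function $v$ with compact support in $\R^n\setminus\{a,b\}$,
\[
\int w\Bigl(r|\nabla v|^2+\Bigl(\kappa^2r-\kappa-\frac E\rho\Bigr)v^2\Bigr)\ge2k\kappa\int w\Bigl(1-\frac{\ell_\pm(s)}\rho\Bigr)v^2 .
\]
\end{lemma}

\begin{proof}
Take $c=0$. The weight $rw=r\pm\mathbf n\cdot x$ has gradient $x/r\pm\mathbf n$. Hence $\nabla(rw)\cdot\nabla r=w$ and $\nabla(rw)\cdot\nabla\rho=w(r\mp2p)/\rho$. Together with the law of cosines, this gives
\[
\dv(rw\nabla r)=nw,\qquad
\dv(rw\nabla s)=w\,\frac{ns\mp p}\rho,\qquad
r|\nabla s|^2=r\,\nabla r\cdot\nabla s=\frac{s^2-p^2}\rho .
\]
The function $G=e^{-\kappa r}h_\pm(s)$ is smooth and positive on $\R^n\setminus\{a,b\}$. By these identities and \eqref{eq:ode},
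\[
\frac{\dv(rw\nabla G)}G=w\Bigl(\kappa^2r-n\kappa+\frac{2k\kappa\,\ell_\pm}\rho-\frac E\rho\Bigr).
\]
Integration by parts gives
\[
\int rw|\nabla v|^2+\int\frac{\dv(rw\nabla G)}G\,v^2=\int rw\,G^2|\nabla(v/G)|^2\ge0 .
\]
The lemma follows, since $n-1=2k$.
\end{proof}

\section{Proof of the two-centre inequality}\label{s3}

We first prove an estimate for a pair of spinors, with independent parameters $\kappa$ and $\lambda$. Put
\[
Q_{a,b}(\psi)=\int r_a|\B\psi|^2-k^2(1-\lambda^2)\int\frac{|\psi|^2}{r_b}.
\]

\begin{proposition}\label{pair}
Let $a\ne b$, $\kappa>0$ and $0<\lambda<1$. For all Schwartz functions $\psi,\varphi\colon\R^n\to\C^N$,
\begin{equation}\label{eq:pair}
Q_{a,b}(\psi)+Q_{b,a}(\varphi)\ge4k\kappa\lambda\,|\langle\varphi,\psi\rangle| .
\end{equation}
\end{proposition}

\begin{proof}
Both sides are continuous in the norm \eqref{eq:norm}, so we may take $\psi,\varphi\in\mathscr C$. The weights $r_a$ and $r_b$ are axially symmetric. By Parseval's identity and \eqref{eq:T}, the quantities $Q_{a,b}(\psi)$, $Q_{b,a}(\varphi)$ and $\langle\varphi,\psi\rangle$ are sums over the modes. It therefore suffices to treat $\psi$ and $\varphi$ in the same mode.

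Choose the orientation $\e$ for which this mode is positive. Inequality \eqref{eq:pair} is unchanged when $(a,\psi)$ and $(b,\varphi)$ are exchanged, so we may assume that $\e$ points from $a$ to $b$.

Apply Lemma~\ref{kato} to $\psi$ with centre $a$, and then Lemma~\ref{scalar} with $\mathbf n=\e$. The term containing $v_-$ has $+\kappa$ in place of $-\kappa$, and so gains $2\kappa$. We obtain
\[
Q_{a,b}(\psi)\ge2k\kappa\int\Bigl[\Bigl(1-\frac{\ell_+}{r_b}\Bigr)w_+v_+^2+\Bigl(1+\frac1k-\frac{\ell_-}{r_b}\Bigr)w_-v_-^2\Bigr].
\]
Since $\ell_-\le\ell_+$ and the coefficients are axially symmetric,
\begin{equation}\label{eq:Qa}
Q_{a,b}(\psi)\ge2k\kappa\int\Bigl(1-\frac{\ell_+}{r_b}\Bigr)|\psi|^2 .
\end{equation}

Next apply Lemma~\ref{kato} to $\varphi$ with centre $b$, and write $\tilde w_\pm,\tilde v_\pm$ for the resulting functions. This time $\mathbf n=-\e$ in Lemma~\ref{scalar}, so $\ell_+$ and $\ell_-$ change places:
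\[
Q_{b,a}(\varphi)\ge2k\kappa\int\Bigl[\Bigl(1-\frac{\ell_-}{r_a}\Bigr)\tilde w_+\tilde v_+^2+\Bigl(1+\frac1k-\frac{\ell_+}{r_a}\Bigr)\tilde w_-\tilde v_-^2\Bigr].
\]
Lemma~\ref{ell} gives $\ell_+-\ell_-\le(s-p)/k\le r_a/k$. Hence
\begin{equation}\label{eq:Qb}
Q_{b,a}(\varphi)\ge2k\kappa\int\Bigl(1-\frac{\ell_-}{r_a}\Bigr)|\varphi|^2 .
\end{equation}
Add \eqref{eq:Qa} and \eqref{eq:Qb}. By \eqref{eq:prod} and the arithmetic-geometric mean inequality, the sum is at least $4k\kappa\lambda\int|\psi||\varphi|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Both sides are continuous in $a$ and $\lambda$, and in $\Psi$ for the norm \eqref{eq:norm}. So we may assume that $a\neq b$, $\lambda\ne0$ and $\Psi\in C_c^\infty(\R^n\setminus\{b\})$. Put $\kappa=\sqrt{1-\lambda^2}$ and $E=k^2\kappa^2$.

Exchanging the two blocks of $(H_0-\lambda)\Psi$ turns it into $(D+M)\Psi$, where
\[
M=\begin{pmatrix}0&-1-\lambda\\ 1-\lambda&0\end{pmatrix}.
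\]
This $2\times2$ matrix has eigenvalues $\pm i\kappa$, and the squares of its entries sum to $2\kappa^2+4\lambda^2$. By Schur's theorem it is unitarily equivalent to
\[
\begin{pmatrix}i\kappa&2|\lambda|\\ 0&-i\kappa\end{pmatrix}.
\]
The change of basis commutes with $D$ and preserves pointwise norms. Let $(\psi_1,\psi_2)$ be $\Psi$ in the new basis, and put
\[
f_1=(D+i\kappa)\psi_1+2|\lambda|\psi_2,\qquad f_2=\B\psi_2 .
\]
Then $|\Psi|^2=|\psi_1|^2+|\psi_2|^2$ and $|(H_0-\lambda)\Psi|^2=|f_1|^2+|f_2|^2$.

Let $\varphi$ be the Schwartz solution of $\B\varphi=k\kappa\,\psi_1/r_b$, and set
\[
X=E\int\frac{|\psi_1|^2}{r_b}=\int r_b|\B\varphi|^2 .
\]
Integration by parts gives $X=k\kappa\langle\B\varphi,\psi_1\rangle=k\kappa\langle\varphi,f_1-2|\lambda|\psi_2\rangle$. We use the Cauchy--Schwarz inequality, and then Proposition~\ref{pair} for the pair $(\psi_2,\varphi)$ with parameter $|\lambda|$:
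\[
\begin{aligned}
2X&\le\int r_a|f_1|^2+E\int\frac{|\varphi|^2}{r_a}+4k\kappa|\lambda|\,|\langle\varphi,\psi_2\rangle|\\
&\le\int r_a|f_1|^2+\int r_a|f_2|^2-E\int\frac{|\psi_2|^2}{r_b}+X .
\end{aligned}
\]
Subtracting $X$ gives $E\int|\Psi|^2/r_b\le\int r_a(|f_1|^2+|f_2|^2)$, as required.
\end{proof}

\section{An illustrative example and sharpness}\label{s4}

One might try to prove \eqref{eq:pair} by showing that $Q_{a,b}(\psi)\ge2k\kappa\lambda\|\psi\|^2$ for a single spinor. The following example, which is not used later, shows that this is false.

\begin{example}
Let $n=3$, $\frac12<\lambda<1$, $a=0$ and $b=t\e$ with $t>0$. Take a constant unit spinor $\phi_0$ with $(\sigma\cdot\e)\phi_0=\phi_0$, and set
\[
\psi=F(r)(1+\sigma\cdot\hat x)\phi_0,\qquad F(r)=r^{\lambda-1}e^{-\kappa r},\qquad r=|x|,\quad\hat x=x/r .
\]
This spinor has finite norm \eqref{eq:norm}. We have $|\psi|^2=2F^2(1+\e\cdot\hat x)$ and
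\[
i\B\psi=\frac Fr\bigl(1+\lambda-(1-\lambda)\sigma\cdot\hat x\bigr)\phi_0 .
\]
It follows that $\int r|\B\psi|^2=(1+\lambda^2)\int|\psi|^2/r$ and $\kappa\|\psi\|^2=\lambda\int|\psi|^2/r$. Thus $Q_{0,0}(\psi)=2\kappa\lambda\|\psi\|^2$. The multipole expansion of $1/r_b$ gives
\[
\int\frac{|\psi|^2}{r_b}-\int\frac{|\psi|^2}r=\frac{8\pi t}3\int_t^\infty F^2\,dr+O(t^{2\lambda}),
\]
which is positive for small $t$. Hence $Q_{0,b}(\psi)<2\kappa\lambda\|\psi\|^2$.

The density of $\psi$ leans towards the second centre, and this causes the loss. Its partner $\varphi$ lies in the same mode and is centred at $b$, so it leans away from the first centre. Inequality \eqref{eq:prod} says that its gain covers the loss.
\end{example}

\begin{proof}[Proof of Proposition~\ref{sharp}]
Put $\lambda=\Lambda(\nu)$, $\kappa=\nu/k$ and $r=|x|$. For a constant $\phi_0\ne0$, define
\[
\phi=r^{k\lambda-k}e^{-\kappa r}\phi_0,\qquad
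\chi=\frac{i\kappa}{1+\lambda}\,\frac{\sigma\cdot x}r\,\phi .
\]
Using $\kappa^2=1-\lambda^2$, we find on $\R^n\setminus\{0\}$ that
\[
D\phi=(1+\lambda+\nu/r)\chi,\qquad D\chi=(\lambda-1+\nu/r)\phi .
\]
So $\Psi=(\phi,\chi)$ solves $(H_0-\lambda)\Psi=\nu\Psi/r$ there. Since $\Psi=o(r^{1-n})$ at the origin and $\Psi/r$ is integrable, the equation holds in distributions on $\R^n$. As $\lambda>0$, we have $\Psi,\,r^{-1/2}\Psi\in L^2$. Hence $\Psi/r\in H^{-1/2}$ and $\Psi=\nu R_\lambda(\Psi/r)\in H^{1/2}$.
\end{proof}

\section{The spectral gap and rigidity}\label{s5}

Write $K_\mu(\lambda)=V_\mu^{1/2}R_\lambda V_\mu^{1/2}$. This is a bounded self-adjoint operator on $L^2$.

\begin{proposition}\label{avg}
If $\mu\ge0$ has mass $\nu$ and $-1<\lambda<1$, then
\[
\|K_\mu(\lambda)\|\le\frac{\nu}{k\sqrt{1-\lambda^2}} .
\]
\end{proposition}

\begin{proof}
Assume that $\nu>0$, and put $\kappa=\sqrt{1-\lambda^2}$. Apply Theorem~\ref{B} to $R_\lambda(r_a^{-1/2}F)$ with $F\in C_c^\infty(\R^n\setminus\{a\})$. By density,
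\begin{equation}\label{eq:ab}
\bigl\|r_b^{-1/2}R_\lambda r_a^{-1/2}\bigr\|\le\frac1{k\kappa}\qquad\text{for all }a,b\in\R^n .
\end{equation}
Let $\Psi\in H^{1/2}$ and $\mathcal N(a)=\|r_a^{-1/2}\Psi\|$. The map $a\mapsto\Psi/r_a$ is bounded and continuous with values in $H^{-1/2}$, and its $\mu$-integral is $V_\mu\Psi$. Hence
\begin{equation}\label{eq:chain}
\begin{aligned}
|\langle V_\mu\Psi,R_\lambda V_\mu\Psi\rangle|
&=\Bigl|\iint\Bigl\langle\frac\Psi{r_b},R_\lambda\frac\Psi{r_a}\Bigr\rangle\,d\mu(a)\,d\mu(b)\Bigr|\\
&\le\frac1{k\kappa}\Bigl(\int\mathcal N\,d\mu\Bigr)^2
\le\frac\nu{k\kappa}\int\mathcal N^2d\mu=\frac\nu{k\kappa}\,\|V_\mu^{1/2}\Psi\|^2 .
\end{aligned}
\end{equation}
The functions $V_\mu^{1/2}\Psi$ are dense in $L^2$, because $V_\mu$ is positive and locally integrable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $-\Lambda(\nu_-)<\lambda<\Lambda(\nu_+)$. By the monotonicity of $R_\lambda$ and Proposition~\ref{avg}, there is $\vartheta\in[0,1)$ such that
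\[
K_{\mu_+}(\lambda)\le K_{\mu_+}(\max\{\lambda,0\})\le\vartheta,\qquad
K_{\mu_-}(\lambda)\ge K_{\mu_-}(\min\{\lambda,0\})\ge-\vartheta .
\]
Take $S$ and $K$ as in Lemma~\ref{BS}. For $F\in L^2$, put $F_\pm=\frac12(1\pm S)F$. The hypothesis on $W$ gives $|W|^{1/2}F_\pm=V_{\mu_\pm}^{1/2}G_\pm$ with $\|G_\pm\|\le\|F_\pm\|$. Therefore
\[
\operatorname{Re}\langle SF,(S-K)F\rangle=\|F\|^2-\langle F_+,KF_+\rangle+\langle F_-,KF_-\rangle\ge(1-\vartheta)\|F\|^2 .
\]
The self-adjoint operator $S-K$ is thus invertible, and Lemma~\ref{BS} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Self-adjointness and part~(1) follow from Theorem~\ref{C} with $\mu_+=\mu$ and $\mu_-=0$. For part~(2), suppose that $\lambda=\Lambda(\nu)$ is in the spectrum. Then $k\kappa=\nu$, where $\kappa=\sqrt{1-\lambda^2}$.

We first produce an eigenfunction. The map $V_\mu^{1/2}\colon H^1\to L^2$ is compact. Indeed, let $\Psi_j\rightharpoonup0$ in $H^1$. For each $a$, Rellich's theorem, the Kato--Herbst inequality and the decay of $1/r_a$ give $\int|\Psi_j|^2/r_a\to0$. These integrals are uniformly bounded, so $\int V_\mu|\Psi_j|^2\to0$ by dominated convergence. Consequently
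\[
K_\mu(\lambda)-K_\mu(0)=\lambda V_\mu^{1/2}R_\lambda R_0V_\mu^{1/2}
\]
is compact. The operator $1-K_\mu(0)$ is invertible by Proposition~\ref{avg}, whereas $1-K_\mu(\lambda)$ is not, by Lemma~\ref{BS}. The Fredholm alternative gives $F\neq0$ with $K_\mu(\lambda)F=F$. Then $\Psi=R_\lambda V_\mu^{1/2}F$ is a nonzero element of $H^{1/2}$ with $\Psi=R_\lambda V_\mu\Psi$.

For this $\Psi$, the two ends of \eqref{eq:chain} are equal. So for $\mu\otimes\mu$-almost every $(a,b)$,
\[
\operatorname{Re}\Bigl\langle r_b^{-1/2}\Psi,\;r_b^{-1/2}R_\lambda\frac\Psi{r_a}\Bigr\rangle=\frac{\mathcal N(b)\,\mathcal N(a)}{\nu}.
\]
The first vector has norm $\mathcal N(b)>0$. By \eqref{eq:ab}, the second has norm at most $\mathcal N(a)/\nu$. Hence it is a positive multiple of the first. By Fubini's theorem, for $\mu$-almost every $a$ there is $c_a>0$ with $R_\lambda(\Psi/r_a)=c_a\Psi$. Applying $H_0-\lambda$ gives
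\[
\frac\Psi{r_a}=c_aV_\mu\Psi\qquad\text{almost everywhere.}
\]
If $\mu$ were not a point mass, this would hold for two distinct points $a,a'$. The ratio $r_a/r_{a'}$ would then be constant almost everywhere on $\{\Psi\ne0\}$, a set of positive measure. This is impossible, because its level sets are spheres or hyperplanes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{hardy}]
Mollifying $\mu$ preserves its mass and gives smooth potentials converging to $V_\mu$ in $L^1_{\mathrm{loc}}$. So it suffices to prove \eqref{eq:h1} when $V=V_\mu$ is smooth. Put
\[
\Psi=\Bigl(\phi,\frac{D\phi}{1+\lambda+V}\Bigr)\in C_c^\infty,\qquad \Phi=(H_0-\lambda-V)\Psi .
\]
The lower block of $\Phi$ vanishes. By \eqref{eq:R}, the upper left block of $R_\lambda$ is positive, so $\langle\Phi,R_\lambda\Phi\rangle\ge0$. Proposition~\ref{avg} gives $K_\mu(\lambda)\le1$. Hence
\[
\begin{aligned}
0\le\langle\Phi,R_\lambda\Phi\rangle
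&=\langle\Psi,(H_0-\lambda)\Psi\rangle-2\langle\Psi,V\Psi\rangle+\langle V\Psi,R_\lambda V\Psi\rangle\\
&\le\langle\Psi,(H_0-\lambda-V)\Psi\rangle
=\int\frac{|D\phi|^2}{1+\lambda+V}+\int(1-\lambda-V)|\phi|^2 .
\end{aligned}
\]
This is \eqref{eq:h1}.

By homogeneity in $\mu$, it is enough to prove \eqref{eq:h2} for $\nu=k$, where $\lambda=0$. Dilating $\mu$ and $\phi$ in \eqref{eq:h1} gives
\[
\int\frac{|D\phi|^2}{\varepsilon+V_\mu}+\varepsilon\int|\phi|^2\ge\int V_\mu|\phi|^2\qquad\text{for every }\varepsilon>0 .
\]
Let $\varepsilon\to0$. For $n=3$ this gives $\nu_1\ge1$ in \eqref{eq:nu1}, and the point charge shows that $\nu_1\le1$.
\end{proof}

\end{document}
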